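\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{Modulation equations for Rayleigh--B\'enard convection with noise in the infinite strip and the infinite layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

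\begin{document}
\maketitle

\begin{abstract}
We study the Boussinesq equations between two rigid plates of infinite extent, near the onset of convection and driven by weak translation invariant noise, such as thermal noise with an ultraviolet cutoff.

In the two-dimensional strip we justify the stochastic Ginzburg--Landau equation. In the three-dimensional layer a whole circle of wave vectors becomes unstable, and we show that the modulation equation is of Hartree type: the flow is close to a Gaussian field whose spectrum solves a closed equation. This gives an explicit law for the rounding of the bifurcation in the heat transport.

Both results hold for every Prandtl number, on the full modulation time scale, with relative error of order almost $\eps^{1/2}$. They apply to every spatially homogeneous Leray solution. Neither uniqueness nor regularity of the flow is assumed.
\end{abstract}

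\section{Introduction}
We consider a fluid between rigid plates, heated from below and subject to small random fluctuations. In suitable units the deviation $u=(v,\theta)$ from the conducting state solves
\begin{equation}\label{e:RB}
\begin{aligned}
\partial_t v+v\cdot\nabla v+\nabla p&=\mathrm{Pr}\,\Delta v+b\,\theta e_z+\eps^{3/2}\partial_tW_v,&\quad \nabla\cdot v&=0,\\
\partial_t\theta+v\cdot\nabla\theta&=\Delta\theta+b\,w+\eps^{3/2}\partial_tW_\theta,& u|_{z=0,1}&=0,
\end{aligned}
\end{equation}
for $(x,z)\in\R^d\times(0,1)$, where $v=(v_h,w)$. The case $d=1$ is the \emph{strip} and $d=2$ is the \emph{layer}. The parameter $b=\sqrt{\mathrm{Pr}\,\mathrm{Ra}}$ is close to its critical value,
\[
b=b_c+\nu\eps^2,\qquad \nu\in\R,\quad 0<\eps\ll1 .
\]
The noise is white in time and translation invariant in $x$. Solutions therefore have infinite energy and are unbounded in space.

Bianchi, Bl\"omker and Schneider \cite{BBS} justified the stochastic Ginzburg--Landau equation on the real line for the cubic Swift--Hohenberg equation, a scalar model of \eqref{e:RB}. They pointed to two open problems. One is convection itself, whose nonlinearity is quadratic. The other is the case of two unbounded directions, where a circle $|k|=k_c$ of wave vectors is critical and a Ginzburg--Landau description cannot be expected. This paper treats both problems for the Boussinesq equations.

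\subsection{Modulation equations for deterministic PDEs}
The Ginzburg--Landau equation for convection goes back to Newell and Whitehead \cite{NW}. Error estimates were proved in \cite{CE,KSM} for cubic models, and by Schneider \cite{S94,S99} for quadratic nonlinearities and hydrodynamic problems in cylinders. These results concern bounded solutions with finitely many critical wave vectors. Our proof starts from a different classical fact, that the linear and the energy stability thresholds of \eqref{e:RB} coincide \cite{Jo}.

\subsection{SPDEs on unbounded domains}
In \cite{BBS} solutions are constructed in weighted spaces, where the sign of the cubic term controls the growth at infinity. The Navier--Stokes nonlinearity has no such sign. We use instead spatially homogeneous solutions with finite mean energy density, in the sense of Vishik and Fursikov \cite{VF} and Basson \cite{Ba}.

\subsection{Modulation equations for SPDEs}
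Graham \cite{Gr} formally derived the stochastic amplitude equation from fluctuating hydrodynamics. Swift and Hohenberg \cite{SH} considered the layer and, following Brazovskii \cite{Br}, applied a self-consistent Hartree approximation to their model. It predicts strong effects of the noise in a window of width (noise variance)$^{2/3}$ around onset; see \cite{OA} for experiments. Mulet and Stariolo \cite{MS} solved the dynamics within that approximation.

Rigorous results for stochastic convection concern bounded cells, where the amplitude equation is an SDE \cite{Bl}; see also \cite{BHP07}. Modulation equations for the cubic Swift--Hohenberg equation were justified on intervals of length $1/\eps$ in \cite{BHP05} and on the line in \cite{BB16,BBS}. An argument for an additional quadratic term is sketched in \cite{BB20}, assuming existence of solutions. In higher dimensions, \cite{FGST,LS} treat anisotropic scalar models with two critical wave vectors on periodic domains. We know of no earlier justification of a modulation equation for \eqref{e:RB} on an unbounded domain.

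\subsection{Outline of the paper and main results}
Section \ref{s:set} fixes the setting and the assumptions on the noise. It defines the critical eigenfunctions $\varphi_k$ and positive constants $\alpha,\gamma,g,\sigma$. Section \ref{s:ex} shows that homogeneous Leray solutions exist, and Section \ref{s:reg} studies the two modulation equations. Errors are measured by the mean energy density $\|f\|^2=\E\int_0^1|f|^2dz$. In this norm the approximations below have size $\eps$. The precise form of the next two statements is Theorem \ref{t:main}.

\begin{theorem}[Strip]
Let $d=1$, and let $A$ solve
\begin{equation}\label{e:GL}
\partial_TA=\gamma\partial_X^2A+\alpha\nu A-g|A|^2A+\sigma\,\partial_T\mathcal W
\end{equation}
with a complex space-time white noise $\partial_T\mathcal W$ built from $W$. Put $u_A=\eps A(\eps^2t,\eps x)e^{ik_cx}\varphi_{k_c}+c.c.$ For all $T_0,\delta>0$, every homogeneous Leray solution satisfies
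\begin{equation}\label{e:main}
\operatorname*{ess\,sup}_{0\le t\le T_0\eps^{-2}}\|u(t)-u_A(t)\|\le C\eps^{-\delta}\big(\|u_0-u_A(0)\|+\eps^{3/2}\big).
\end{equation}
\end{theorem}

\begin{theorem}[Layer]
Let $d=2$, and let $n(T,\xi)$, $\xi\in\R$, solve the Hartree equation
\begin{equation}\label{e:H}
\partial_Tn=2\big(\alpha\nu-\gamma\xi^2-g\,q(T)\big)n+\sigma^2,\qquad q(T)=\frac{k_c}{2\pi}\int_\R n(T,\xi)\,d\xi .
\end{equation}
Then \eqref{e:main} holds for every homogeneous Leray solution, where $u_A$ is an explicit Gaussian superposition of the modes $e^{ik\cdot x}\varphi_k$, driven by $W$, with spectral density $\eps\,n\big(\eps^2t,(|k|-k_c)/\eps\big)$ near the critical circle.
\end{theorem}

Both theorems include the fluid that starts at rest. The relative error is of the same order as in \cite{BBS}. The Nusselt number $\mathrm{Nu}=1+b^{-1}\E\int_0^1w\theta\,dz$ measures the heat transport.

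\begin{corollary}[Rounded bifurcation]\label{c:Nu}
In the layer, if $\|u_0-u_A(0)\|\le C\eps^{3/2}$, then for almost all $t\le T_0\eps^{-2}$
\[
\mathrm{Nu}(t)-1=\frac{\alpha}{2b_c}\,\eps^2q(\eps^2t)+O(\eps^{5/2-\delta}).
\]
For every $\nu\in\R$, $q(T)$ converges as $T\to\infty$ to the unique positive root of
\begin{equation}\label{e:qstar}
g\,q^3-\alpha\nu\,q^2=\frac{k_c^2\sigma^4}{16\gamma}.
\end{equation}
\end{corollary}

In Section \ref{s:res} we add correctors to $u_A$ and bound the residual. Section \ref{s:app} contains the main argument. The energy inequality for the error is exactly quadratic, so the error need not be small pointwise. By the reflection symmetry in the midplane, its largest term vanishes on the critical modes. The remaining growth rate is of order $\eps^2$ times the squared amplitude, which is unbounded. Even on a block of polynomial size, a supremum bound gives a rate $C\eps^2\log(1/\eps)$ in the layer. This would destroy the estimate at a finite value of $T_0$. We prove that the true rate on a block is $o(\eps^2\log(1/\eps))$ with overwhelming probability, using a bound for Gaussian operators. On the exceptional blocks we stop the approximation.

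\subsection{Outlook}
The noise here has an ultraviolet cutoff, which Leray theory requires, and the supremum in \eqref{e:main} is outside the expectation. In the layer the initial data are close to an isotropic Gaussian field. The first-order transition to rolls predicted in \cite{SH} concerns times longer than $T_0\eps^{-2}$, and we prove nothing about it.

\section{Setting}\label{s:set}
Write $Ku=(\theta e_z,w)$, $L_bu=(\mathrm{Pr}\,\Delta v,\Delta\theta)+bKu$ and $L=L_{b_c}$. Put $B(u,u')=v\cdot\nabla u'$ and $B^\sharp(u,u')=B(u,u')+B(u',u)$. The operators $L_b$ are defined by their symmetric forms on divergence free fields. Let $T_\eps=T_0\eps^{-2}$. Constants never depend on $\eps$ or on the solution.

The reflection $\mathcal Su(x,z)=(v_h,-w,-\theta)(x,1-z)$ commutes with $L_b$, and $B(\mathcal Su,\mathcal Su')=\mathcal SB(u,u')$. We call $u$ \emph{even} if $\mathcal Su=u$ and \emph{odd} if $\mathcal Su=-u$. Thus $B$ of two odd fields is even. Even and odd fields are orthogonal in $z$ for each $x$.

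\subsection{Spaces}
Horizontal translations act on the filtered probability space by measure preserving maps that leave each $\mathcal F_t$ invariant. A random field is \emph{homogeneous} if translating the sample translates the field. We view fields as functions of $x$ with values in $\sH=L^2(0,1)^{d+2}$ or $\sV=H^1_0(0,1)^{d+2}$, and put
\[
\langle f,f'\rangle=\E\int_0^1f\cdot f'\,dz,\qquad \|f\|^2=\langle f,f\rangle,\qquad |f(x)|_1=|f(x)|_{\sV}+|\nabla_xf(x)|_{\sV}.
\]
Then $|B(f,f')|_{\sH}\le C|f|_1|f'|_1$ at each $x$. The \emph{flux} is $\bar v_h=\int_0^1v_h\,dz$. It vanishes for odd fields. Let $\cV$ be the space of homogeneous $u$ with $\|\nabla u\|<\infty$, $u|_{z=0,1}=0$ and $\nabla\cdot v=0$, and with zero flux if $d=1$.

By Stone's theorem a homogeneous $f$ has a spectral measure $\mu_f$. Bounded symbols define multipliers $\mathfrak m(D)$, $D=-i\nabla_x$, with $\|\mathfrak m(D)f\|^2\le\int|\mathfrak m|^2d\mu_f$. They commute with $\E[\,\cdot\,|\mathcal F_t]$. Spectral \emph{densities} refer to $dk/(2\pi)^d$. A field is \emph{band-limited} if its spectrum lies in a fixed ball. Such a field is its own convolution with a Schwartz function. Hence on a cube $\Box$ of side $2\Lambda\ge1$
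\begin{equation}\label{e:sup}
\big\|\sup\nolimits_\Box|f|_1\big\|_{L^p(\Omega)}\le C\Lambda^{d/p}\big\||f(0)|_{\sV}\big\|_{L^p(\Omega)},\qquad p\ge1 .
\end{equation}
We write $f=\cO(\eps^s)$ if $\||f(t,x)|_{\sH}\|_{L^p(\Omega)}\le C_p\eps^s$ for all $p$ and $t\le T_\eps$. We write $f=\cO_1(\eps^s)$ if this holds for $|f|_1$.

We use two standard facts on Wiener chaos \cite{Ja}. A Hilbert space valued Gaussian polynomial $X$ of degree $j$ satisfies $\|X\|_{L^p}\le p^{j/2}\|X\|_{L^2}$ for $p\geq2$. A bounded $j$-linear multiplier, applied to jointly Gaussian fields with densities $\rho_1,\dots,\rho_j$, has a $j$-th chaos component with density at most $C\rho_1*\dots*\rho_j$. For $j=2$ the remaining component is the mean, which is constant in $x$.

Finally we need divergence free cutoffs. Fix $\beta\in C_c^\infty(0,1)$, symmetric about $1/2$, with integral one. If $\bar v_h=\nabla^\perp s$, with $s=0$ for zero flux, and $\chi\in C_c^\infty(\R^d)$, put
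\begin{equation}\label{e:cut}
\mathsf C_\chi u=\chi u+\Big(\beta s\nabla^\perp\chi,\ -\nabla\chi\cdot\int_0^z(v_h-\beta\bar v_h)\,dz',\ 0\Big).
\end{equation}
This field is divergence free, vanishes on the plates, and is linear in $\chi$.

\subsection{The linear problem}
Let $L_k$ be the restriction of $L$ to the modes $e^{ik\cdot x}$. Throughout,
\[
r=\big||k|-k_c\big|,\qquad \cA=\{k:r\le\delta_0\}.
\]
The next lemma is well known from numerical computations, which give $\mathrm{Ra}_c\approx1707.76$ and $k_c\approx3.12$. We include a proof based on the classical series for the neutral curve, see \cite{Ch}.

\begin{lemma}\label{l:spec}
There are $b_c,k_c,\gamma,\delta_0,c>0$ with the following properties.
\begin{enumerate}
\item For $r\le2\delta_0$ the top eigenvalue $\lambda(k)$ of $L_k$ is simple, radial and smooth, with $\lambda=-\gamma r^2+O(r^3)\le-cr^2$. Its normalised eigenfunction $\varphi_k$ is odd, smooth in $k$ and equivariant under $O(d)$, and $\varphi_{-k}=\bar\varphi_k$. Moreover $\alpha:=(K\varphi_k,\varphi_k)_{\sH}>0$ at $|k|=k_c$.
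\item Let $\Phi$ be the multiplier with symbol $\varphi_k$, and let $P=\Phi1_\cA(D)\Phi^*$. Then for $R\in\cV$
\begin{equation}\label{e:gap}
\mathcal D(R):=-\langle LR,R\rangle\ge c\|\nabla(1-P)R\|^2+c\|(\Delta_x+k_c^2)PR\|^2 .
\end{equation}
\item On even fields $L$ is invertible. The symbol of $L^{-1}$ is bounded from $\sH$ to $\sV$. It is smooth for $d=1$. For $d=2$ it is smooth away from $0$, with gradient $O(1/|k|)$ near $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=\varrho\omega$ with $|\omega|=1$, a divergence free mode has the form $v_h=\omega\phi'+\omega^\perp\upsilon$, $w=-i\varrho\phi$, with $\phi\in H^2_0$ and $\upsilon\in H^1_0$. For $d=1$ there is no $\upsilon$, and the zero flux condition makes this valid at $k=0$ too. In these variables the form of $L_b$ is a polynomial in $\varrho$ on a fixed space. The component $\upsilon$ decouples and is damped. The form is negative definite at $k=0$, where $w=0$, and for large $|k|$.

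Let $y=|k|^2/\pi^2>0$ and $\rho=\mathrm{Ra}/\pi^4\le20$, and expand $w=\sum w_j\sin j\pi z$. After minimising over $\theta$, the form of $-L_b$ is a positive multiple of
\[
\sum_jc_j|w_j|^2,\qquad c_j=(j^2+y)^2-\frac{\rho y}{j^2+y}.
\]
The conditions $w'(0)=w'(1)=0$ read $\sum_{j\text{ odd}}jw_j=\sum_{j\text{ even}}jw_j=0$. Since $y/(j^2+y)^3\le4/(27j^4)$, we have $c_2>0$, and $c_j\ge0.96(j^2+y)^2$ for $j\ge3$. So the even indices give a positive form. Minimising over $w_3,w_5,\dots$ leaves $F|w_1|^2$, where
\[
F(y,\rho)=c_1+\frac1\Sigma,\qquad \Sigma=\sum_{j=3,5,\dots}\frac{j^2}{c_j}.
\]
For $y\ge3$ we have $c_1>0$. Let $0\le y\le3$, and let primes denote $\partial_y$. Then $c_j''\ge2$ for all $j$, and $0<c_j'\le2(j^2+y)$ for $j\ge3$. Hence
\[
\Sigma''\le\frac8{0.96^3}\sum_{j=3,5,\dots}j^{-6}<0.0131,\qquad \Sigma\ge\frac9{144}+\frac{25}{784}>0.094,
\]
and therefore $F''\ge2-\Sigma''/\Sigma^2>1/2$.

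Next, $F(y,0)>0$, $F(0,\rho)>0$, and $\partial_\rho F<0$ for $y>0$. Also $F(1,20)<0$, because there $c_1=-6$, while the terms $j=3,5,\dots,13$ of $\sum j^2/(j^2+1)^2$ add up to more than $1/6$. So there is exactly one $\rho_c<20$ with $\min_yF(y,\rho_c)=0$. The minimum is attained at one point and is nondegenerate. This defines $b_c$ and $k_c$.

The kernel of $L_k$ at $|k|=k_c$ is one-dimensional. It involves only odd $j$, so it is odd. On it $b_c\alpha$ equals the dissipation, so $\partial_b\lambda=\alpha>0$. Near $(k_c,b_c)$ the top eigenvalue and $F$ vanish on the same curve $b=b(|k|)$. This curve has $b'(k_c)=0$ and $b''(k_c)>0$, so $2\gamma=\alpha b''(k_c)>0$. The remaining claims follow from analytic perturbation theory in $\varrho$, compactness and G\aa rding's inequality. We choose the components $w,\theta$ of $\varphi_k$ real and radial in $k$.
\end{proof}

Let $\tilde P=\Phi\tilde\zeta(D)\Phi^*$, where $\tilde\zeta$ is smooth and radial, equals $1$ on $\cA$, and is supported in $\{r<2\delta_0\}$. We take $\delta_0<k_c/4$. For odd $\psi$ define the cubic term
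\[
\cC(\psi)=B^\sharp\big(\psi,L^{-1}B(\psi,\psi)\big).
\]
For $d=1$ let $\psi_*=e^{i(k_cx+\vartheta)}\varphi_{k_c}+c.c.$ with a uniform random phase $\vartheta$. For $d=2$ let $\psi_*=\Phi a_*$, where $a_*$ is Gaussian with the uniform probability on $|k|=k_c$ as spectral measure. We set
\begin{equation}\label{e:g}
g=\frac{\langle\cC(\psi_*),\psi_*\rangle}{\|\psi_*\|^2}=\frac{\langle B(\psi_*,\psi_*),-L^{-1}B(\psi_*,\psi_*)\rangle}{\|\psi_*\|^2}.
\end{equation}
The second equality is the antisymmetry of $B$. The mean of the temperature component of $B(\psi_*,\psi_*)$ is $\partial_z\E[w\theta]$. It is not zero, because $\E[w\theta]$ vanishes on the plates and $\alpha>0$. Thus $g>0$.

\subsection{Noise and solutions}
\begin{assumption}\label{a:noise}
$W$ is a homogeneous $(\mathcal F_t)$-Wiener process in $\cV$. Its covariance has a spectral density $Q(k)$ with compact support, which is continuous in trace norm for $k\ne0$ and satisfies $\sup_k\tr\big((1-L_k)Q(k)\big)<\infty$. Near $|k|=k_c$ the function $\sigma(k)=(Q(k)\varphi_k,\varphi_k)^{1/2}$ is radial, Lipschitz and positive. We write $\sigma$ for its value on $|k|=k_c$, and we shrink $\delta_0$ so that these properties hold on $\cA$.
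\end{assumption}

The covariance of thermal noise is a multiple of the Stokes operator for $v$ and of $-\Delta$ for $\theta$. It satisfies the assumption after a smooth spectral cutoff at any sufficiently high fixed level.

Let $\mathcal X$ be the space of compactly supported divergence free fields in $H^3(\R^d;\sV)$. Let $(\cdot,\cdot)$ be the scalar product of $L^2(\R^d\times(0,1))$.

\begin{definition}[Homogeneous Leray solution]
Let $u_0$ be homogeneous and $\mathcal F_0$-measurable with $\|u_0\|<\infty$. A progressively measurable $u\in L^2(0,T_\eps;\cV)$ is a homogeneous Leray solution if for almost all $t$
\begin{gather}
(u_t,\phi)=(u_0,\phi)+\int_0^t\big[(L_bu,\phi)+(B(u,\phi),u)\big]ds+\eps^{3/2}(W_t,\phi)\quad\text{a.s. for all }\phi\in\mathcal X,\label{e:weak}\\
\|u_t\|^2\le\|u_0\|^2+2\int_0^t\langle L_bu,u\rangle\,ds+\eps^3\|W_t\|^2 .\label{e:energy}
\end{gather}
\end{definition}

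\section{Existence of solutions}\label{s:ex}
This section is not used later. It shows that the class of solutions is not empty, by the periodic approximation of \cite{VF,Ba}. It covers $u_0=0$ and the data $\Psi^a(0)$ of Section \ref{s:res}.

\begin{theorem}
Let $u_0\in\cV$ have zero flux and satisfy $\E\int_0^1\theta_0^4\,dz<\infty$. Then on some probability space there is a homogeneous Leray solution whose initial value has the law of $u_0$.
\end{theorem}

\begin{proof}
Take $\chi$ supported in $(0,\ell)^d$ and equal to $1$ on $[1,\ell-1]^d$, with bounded gradient. Extend $\mathsf C_\chi u_0$ periodically and shift it by a uniform random vector. The result is homogeneous. As $\ell\to\infty$ it converges to $u_0$ locally in law, and its norm converges to $\|u_0\|$. Let $W^\ell$ have Fourier modes $0\ne k\in(2\pi/\ell)\mathbb Z^d$ with covariances $\ell^{-d}Q(k)$.

Project the periodic velocity equation onto the first $N_\ell$ eigenspaces of the Stokes operator, with zero flux if $d=1$. Keep the temperature equation, which is linear with a smooth drift. This system has a unique global solution $u^\ell$. It is homogeneous and satisfies \eqref{e:energy} with $W^\ell$. So $u^\ell$ is bounded in $L^2(0,T_\eps;\cV)$.

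The function $\theta^\ell-bz$ solves an advection-diffusion equation with additive noise and boundary values $0$ and $-b$. It\^o's formula for the mean of $(|\theta^\ell-bz|-|b|)_+^4$ bounds $\E\int_0^1|\theta^\ell|^4dz$ uniformly in $\ell$ and $t$.

Fix a sequence of smooth divergence free fields $\phi_i$ with compact support in the open layer that is dense in $\mathcal X$. Choose $N_\ell$ so large that \eqref{e:weak} holds for each $\phi_i$ up to an error tending to zero. Up to this error, $(u^\ell-\eps^{3/2}W^\ell,\phi_i)$ has bounded expected variation in $t$. So $(u^\ell,\phi_i)$ is tight in $L^2(0,T_\eps)$.

The $\phi_i$ separate divergence free fields that vanish on the plates. Indeed, a velocity annihilated by all of them is the gradient of a harmonic function and vanishes on the plates, so it is zero. Fix an integrable weight in $x$. By Rellich's theorem and a contradiction argument, each local $L^2$-norm of such fields is bounded by an arbitrarily small multiple of the weighted $H^1$-norm plus a multiple of finitely many $|(u,\phi_i)|$. Hence $u^\ell$ is tight in $L^2(0,T_\eps;L^2_{\rm loc})$.

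By Skorokhod's theorem we may assume that $(u_0^\ell,u^\ell,W^\ell)$ converges almost surely along a subsequence. This gives \eqref{e:weak}. The fourth moment bound makes $w^\ell\theta^\ell$ uniformly integrable, so the buoyancy term in \eqref{e:energy} converges. Fatou's lemma handles the other terms. Translation invariance of the joint law and independence of the increments of $W$ from the past persist in the limit. We conclude by passing to the canonical probability space.
\end{proof}

\section{Regularity for the modulation equations}\label{s:reg}
We write $T=\eps^2t$ and $X=\eps x$, and fix $C_0>0$.

\subsection{The Ginzburg--Landau equation}\label{s:GL}
Let $d=1$ and $\cA_+=\cA\cap\{k>0\}$. Enlarge the probability space by an independent homogeneous complex cylindrical Wiener process $\Xi'$, and put
\[
\Xi=1_{\cA_+}(D)\sigma(D)^{-1}\Phi^*W+(1-1_{\cA_+}(D))\Xi',\qquad \mathcal W(T,X)=\eps^{1/2}e^{-ik_cx}\Xi(t,x).
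\]
Then $\mathcal W$ is a standard complex cylindrical Wiener process. Let $A_0$ be $\mathcal F_0$-measurable with $\|A_0\|_{W^{1,\infty}}\le C_0$, and assume that $e^{ik_cx}A_0(\eps x)$ is homogeneous.

Let $\mathcal Z_j$ solve $d\mathcal Z_j=(\gamma\partial_X^2-j)\mathcal Z_j\,dT+\sigma\,d\mathcal W$ with zero initial value. By \cite[Theorem 4.1]{BBS} and a rescaling, \eqref{e:GL} has a unique solution $A=\mathcal Z_0+A^r$ with $A^r\in L^\infty_TL^2\cap L^2_TH^1\cap L^4_TL^4$ for the weight $(1+X^2)^{-2}$. We write
\[
(a,\mathfrak z,a^r)(t,x)=\eps e^{ik_cx}(A,\mathcal Z_0,A^r)(T,X),\qquad u_A=a\varphi_{k_c}+c.c.
\]
By uniqueness these fields are homogeneous. The exponent $1/3<1/2$ in the next lemma is essential. For the real equation such tails were obtained in \cite{MW}.

\begin{lemma}\label{l:GL}
For $T\le T_0$ and $p\ge2$, with norms in $L^p(\Omega)$,
\[
\|A\|_{L^p}\le Cp^{1/3},\qquad \|\partial_XA^r\|_{L^p}\le C_p,\qquad \|A(X)-A(X')\|_{L^p}\le C_p|X-X'|^{1/2}.
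\]
Moreover $\int_0^{T_0}\E|\partial_X^2A^r|^2dT\le C$.
\end{lemma}

\begin{proof}
For $j\ge1$ we have $\|\mathcal Z_j\|_{L^p}\le Cp^{1/2}j^{-1/4}$. By Young's inequality $y=|A-\mathcal Z_j|^2$ satisfies weakly, for every $\varsigma>0$,
\[
\partial_Ty-\gamma\partial_X^2y\le-gy^2+H\le-2g\varsigma y+g\varsigma^2+H,\qquad H=C(j^2+|\mathcal Z_j|^4).
\]
Duhamel's formula and Minkowski's inequality give
\[
\|y\|_{L^p}\le C_0^2+\varsigma+C\varsigma^{-1}(j^2+p^2/j).
\]
Choose $j=\varsigma=p^{2/3}$ to get the first bound.

The function $A^r$ solves a heat equation with initial value $A_0$ and forcing $\alpha\nu A-g|A|^2A$, which is bounded in every $L^p(\Omega)$. Duhamel's formula gives the second bound. The third follows, since $\mathcal Z_0$ satisfies it. The last bound is maximal $L^2$-regularity, which follows from the spectral representation.
\end{proof}

\subsection{The Hartree equation}\label{s:H}
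Let $d=2$ and $0\le n_0(\xi)\le C_0/(1+\xi^2)$. The substitution in the next proof is standard in the physics literature, see \cite{MS}.

\begin{lemma}\label{l:H}
Equation \eqref{e:H} has a unique global solution with $n(0)=n_0$ and continuous $q$. It satisfies $0\le n\le C/(1+\xi^2)$ on $[0,T_0]$, and $q(T)$ tends to the positive root of \eqref{e:qstar}.
\end{lemma}

\begin{proof}
Put $m=\alpha\nu-gq$ and $y(T)=\exp(-2\int_0^Tm)$. Then \eqref{e:H} is equivalent to
\[
yn=n_0e^{-2\gamma\xi^2T}+\sigma^2\int_0^Te^{-2\gamma\xi^2(T-S)}y(S)\,dS,\qquad y'=-2\alpha\nu y+2g\,qy .
\]
Integration in $\xi$ gives $qy=f+c_0\int_0^T(T-S)^{-1/2}y(S)\,dS$. Here $f\ge0$ is bounded, continuous and determined by $n_0$, and $c_0=k_c\sigma^2/\sqrt{8\pi\gamma}$. So $y$ solves a linear Volterra equation, which has a unique global positive solution. The bound on $n$ follows.

Let $s>\max(0,-2\alpha\nu)$ be the root of $s+2\alpha\nu=2gc_0\sqrt{\pi/s}$. Then $e^{-sT}y$ solves a renewal equation. Its kernel is a probability density with finite mean, and its forcing is positive, continuous and exponentially decaying. By the renewal theorem \cite[Chapter XI]{Fe}, $e^{-sT}y$ has a positive limit. Hence $q\to c_0\sqrt{\pi/s}$. Eliminating $s$ gives \eqref{e:qstar}.
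\end{proof}

Let $\Xi=1_\cA(D)\sigma(D)^{-1}\Phi^*W$. Let $a(0)$ be a real, centred, homogeneous, $\mathcal F_0$-measurable Gaussian field with density $\eps n_0((|k|-k_c)/\eps)1_\cA$. Define
\begin{equation}\label{e:a}
da=\big(-\gamma(|D|-k_c)^2+\eps^2m(\eps^2t)\big)a\,dt+\eps^{3/2}\sigma\,d\Xi,\qquad u_A=\Phi a .
\end{equation}
By \eqref{e:H}, $a(t)$ has density $\eps n(T,(|k|-k_c)/\eps)1_\cA$. In particular
\begin{equation}\label{e:anorm}
\|a\|^2=\eps^2q(T)+O(\eps^3\log(1/\eps)).
\end{equation}

\section{Residual}\label{s:res}
For a process $U_t=U_0+\int_0^t\dot U\,ds+M_t$ with drift $\dot U$ and martingale part $M$, define
\[
\Res(U)=\dot U-L_bU+B(U,U).
\]
We measure it in the dual norm
\[
\|f\|_*=\sup\{\langle f,R\rangle:\ R\in\cV,\ \mathcal D(R)+\eps^2\|R\|^2\le1\}.
\]
Put $h(k)=((|k|^2-k_c^2)^2+\eps^2)^{-1}$, so that $h\le\eps^{-2}$ and $\int h\le C/\eps$. By \eqref{e:gap},
\begin{equation}\label{e:star}
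\|f\|_*\le C\|f\|+C\|h^{1/2}(D)Pf\|\le C\|f\|+C\eps^{-1}\|Pf\| .
\end{equation}
Also $\|Lf\|_*\le C\|\nabla f\|$ for $f\in\cV$.

\begin{theorem}[Residual]\label{t:res}
For $d=1,2$ there is an adapted, band-limited process $U$ in $\cV$ with $U-u_A=\cO(\eps^{3/2})$ and, for every $\delta>0$,
\begin{equation}\label{e:res}
\int_0^{T_\eps}\|\Res(U)\|_*^2\,dt+\sup_{t\le T_\eps}\|M_t-\eps^{3/2}W_t\|^2\le C\eps^{3-\delta}.
\end{equation}
The fields $U$, $\dot U$ and $(M_t-M_s)/\sqrt{t-s}$ are $\cO_1(1)$. The flux of $U$ has no spectrum in $\{|k|<\eps^5\}$.
\end{theorem}

The proof occupies the rest of this section. We call a term \emph{harmless} if its norm $\|\cdot\|_*$ is at most $C_\delta\eps^{5/2-\delta}$ for every $\delta>0$. By \eqref{e:star} the following are harmless:
\begin{itemize}
\item[(a)] terms $\cO(\eps^{7/2})$;
\item[(b)] terms $\cO(\eps^{5/2})$ annihilated by $P$, in particular even or $x$-independent ones;
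\item[(c)] terms $B(f,f')$ with jointly Gaussian band-limited $f,f'$ of density $O(\eps^3)$ in $\sV$.
\end{itemize}
For (c), the mean falls under (b). The second chaos has density $O(\eps^6)$, and $\eps^6\int h\le C\eps^5$.

\subsection{Stochastic convolution}
Let $\Pi$ be the spectral projection onto $\{-L\le\eps^{-2}\}$, and solve
\[
dZ=\big(L+\eps^2m(\eps^2t)P\big)Z\,dt+\eps^{3/2}\Pi\,dW .
\]
For $d=2$ we take $m=\alpha\nu-gq$ and $Z(0)=\Phi a(0)$. For $d=1$ we take $m=0$ and $Z(0)=0$. Write $Z=Z_c+Z^o+Z^e$, where $Z_c=PZ$, and $Z^o,Z^e$ are the odd and even parts of $(1-P)Z$. Lemma \ref{l:spec} and Assumption \ref{a:noise} give the following bounds for the densities in $\sV$:
\begin{equation}\label{e:dens}
Z_c:\ C\eps^3h;\qquad LZ_c,\ Z^o,\ Z^e,\ L^{-1}Z^e:\ C\eps^3;\qquad LZ:\ C\eps .
\end{equation}

For $d=1$ fix a smooth $\zeta_+$ supported in $\cA_+$ and equal to $1$ near $k_c$. Define the critical part $\Psi$ of the approximation and its leading term $\Psi^a$ by
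\begin{align*}
\Psi&=Z_c+(\Phi\zeta_+(D)a^r+c.c.),&\Psi^a&=\Phi\zeta_+(D)a+c.c.&&(d=1),\\
\Psi&=Z_c,&\Psi^a&=\Phi a&&(d=2).
\end{align*}
In both cases
\begin{equation}\label{e:PsiG}
\Psi-\Psi^a\text{ is Gaussian and band-limited, with density }O(\eps^3).
\end{equation}
Indeed, $\Psi-\Psi^a$ is the difference of two linear solutions, namely $Z_c$ and the field built from $\mathfrak z$ or from \eqref{e:a}. On $\cA$ their propagators satisfy
\[
|e^{\lambda(k)s}\sigma(k)-e^{-\gamma r^2s}\sigma|+|e^{\lambda(k)s}-e^{-\gamma r^2s}|\le Cre^{-cr^2s}.
\]
The square of the right side has a bounded integral over $s>0$. The initial data contribute at most $C\eps n_0r^2\le C\eps^3$. Where $\zeta_+\ne1$, $r$ is bounded below and each term has density $O(\eps^3)$.

For $d=1$ we use the following observation repeatedly. Let $f=e^{ijk_cx}f_0(\eps x)$, where $f_0$ is a polynomial in $A$ and $\bar A$. Let $\mathfrak m$ be a smooth symbol with compact support. Then
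\begin{equation}\label{e:freeze}
\mathfrak m(D)f=\mathfrak m(jk_c)f+\cO(\eps^{1/2}).
\end{equation}
To see this, write $\mathfrak m(D)$ as a convolution with a Schwartz kernel and use the H\"older bound of Lemma \ref{l:GL}. Applied to the symbols of $\Psi^a$ and $\partial_x\Psi^a$, it gives
\begin{equation}\label{e:Psi1}
\Psi=a\varphi_{k_c}+c.c.+\cO(\eps^{3/2}),\qquad \partial_x\Psi=ik_ca\varphi_{k_c}+c.c.+\cO(\eps^{3/2}),
\end{equation}
with errors measured in $\sV$. Lemma \ref{l:GL} also gives $(\partial_x-ik_c)a^r=\cO(\eps^2)$, hence $\partial_t\zeta_+(D)a^r=\cO(\eps^2)$. So in both dimensions
\begin{equation}\label{e:Psidot}
\Psi=\cO_1(\eps),\qquad \dot\Psi=LZ_c+\cO_1(\eps^2)=\cO_1(\eps^{3/2}),
\end{equation}
and the martingale part of $\Psi$ is $\eps^{3/2}PW$.

\subsection{Correctors}
We put
\[
\Psi_2=L^{-1}B(\Psi,\Psi),\qquad Y=-\tilde PB^\sharp(\Psi,L^{-1}Z^e),\qquad U'=\Psi+Z^o+Z^e+\Psi_2+Y .
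\]
Here $\Psi_2=\cO_1(\eps^2)$ is even and $Y=\cO_1(\eps^{5/2})$ is odd. The $L^p$-bounds follow for $d=1$ from the integrability of the kernels. For $d=2$ they follow from the $L^2$-bounds, because all fields are Gaussian polynomials. The corrector $Y$ averages the product of slow and fast modes by It\^o's formula, as in \cite{BHP07,BB20}.

By It\^o's formula the martingale parts of $\Psi_2$ and $Y$ have increments $\sqrt{t-s}\,\cO_1(\eps^{5/2})$. The It\^o corrections are $O(\eps^3)$ and, by homogeneity, constant in $x$. In particular $\tilde P$ annihilates the correction for $Y$. Also $\|(1-\Pi)W_t\|^2\le C\eps^2t$. This proves the martingale bound in \eqref{e:res} for $U'$. With \eqref{e:dens} it also proves the bounds $\cO_1(1)$.

As a functional on $\cV$ the term $B(\Psi,\Psi)-L\Psi_2$ vanishes. Therefore
\begin{align*}
\Res(U')={}&I+\big[\dot Y+B^\sharp(\Psi,Z^e)\big]+\dot\Psi_2+B^\sharp(\Psi,Z^o+Y)-LY\\
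&-\nu\eps^2K(U'-\Psi)+B(U'-\Psi,U'-\Psi),
\end{align*}
where
\[
I=\dot\Psi-L\Psi-\nu\eps^2K\Psi+\cC(\Psi).
\]
The bracket equals
\[
(1-\tilde P)B^\sharp(\Psi,Z^e)-\tilde PB^\sharp(\dot\Psi,L^{-1}Z^e).
\]
Its first part is of type (b). Its second part is a sum of types (a) and (c), by \eqref{e:Psidot}. The terms $\dot\Psi_2$ and $B^\sharp(\Psi,Z^o+Y)$ are even and of type (b). Next, $\|LY\|_*\le C\eps^{5/2}$, and the term with $K$ is of type (a). The last term is $B(Z^o+Z^e,Z^o+Z^e)+\cO(\eps^{7/2})$. So all terms except possibly $I$ are harmless.

\subsection{The cubic term in the strip}
Let $d=1$ and $\varphi=\varphi_{k_c}$. By \eqref{e:Psi1}, $B(\Psi,\Psi)$ is a combination of $|a|^2$, $a^2$ and $\bar a^2$ with fixed even profiles in $z$, up to $\cO(\eps^{5/2})$. By Lemma \ref{l:spec}(3) and \eqref{e:freeze}, the same holds in $\sV$ for $\Psi_2$ and $\partial_x\Psi_2$. Hence
\[
\cC(\Psi)=|a|^2a\,\mathsf c_1+a^3\mathsf c_3+c.c.+\cO(\eps^{7/2}),
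\]
where $\mathsf c_1,\mathsf c_3\in\sH$ are the profiles obtained for a constant amplitude. The number $(\mathsf c_1,\varphi)_{\sH}$ is real by the symmetry $x\mapsto-x$, so it equals $g$ by \eqref{e:g}. The symbol of $\tilde P$ vanishes at $3k_c$. Another use of \eqref{e:freeze} gives
\begin{equation}\label{e:cub1}
\tilde P\big(\cC(\Psi)-\nu\eps^2K\Psi\big)=(g|a|^2a-\alpha\nu\eps^2a)\varphi+c.c.+\cO(\eps^{7/2}).
\end{equation}
On the other hand, the equation for $A^r$ yields $\dot\Psi-L\Psi=I_1+I_2$ with
\begin{align*}
I_1&=-\Phi\zeta_+(D)\big(\gamma(D-k_c)^2+\lambda(D)\big)a^r+c.c.,\\
I_2&=\Phi\zeta_+(D)(\alpha\nu\eps^2a-g|a|^2a)+c.c.
\end{align*}
By \eqref{e:freeze}, $I_2$ cancels \eqref{e:cub1} up to $\cO(\eps^{7/2})$. So $I-I_1=\cO(\eps^3)$ and $P(I-I_1)$ has norm $O(\eps^{7/2})$, which makes $I-I_1$ harmless. The symbol in $I_1$ is $O(r^3)$, and $h^{1/2}r^3\le Cr^2$. Thus by Lemma \ref{l:GL}
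\[
\int_0^{T_\eps}\|I_1\|_*^2\,dt\le C\eps^4\int_0^{T_0}\E|\partial_X^2A^r|^2dT\le C\eps^4 .
\]

\subsection{The cubic term in the layer}
Let $d=2$. Now $\Psi$ is Gaussian, $\dot\Psi-L\Psi=\eps^2m\Psi$, and $I=\cO(\eps^3)$. The term $\cC(\Psi)$ is a trilinear multiplier with a bounded symbol. We split it into its first and third chaos.

The third chaos has density at most $C\eps^9h*h*h$. We claim that
\begin{equation}\label{e:L4}
\int(h*h*h)\,h\,dk=C\|\check h\|_{L^4}^4\le C\eps^{-4-\delta},
\end{equation}
where $\check h$ is the inverse Fourier transform. Indeed $\check h(x)=\frac1{2\pi}\int h(\varrho)J_0(\varrho|x|)\varrho\,d\varrho$, and $J_0(|\cdot|)\in L^p(\R^2)$ for $p>4$. Minkowski's inequality gives $\|\check h\|_{L^p}\le C_p/\eps$ for these $p$. Interpolation with $\|\check h\|_{L^2}\le C\eps^{-3/2}$ proves \eqref{e:L4}. By \eqref{e:star} the third chaos is harmless.

By Wick's formula and isotropy, $P$ applied to the first chaos is $\Gamma(D)\Psi$, where
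\[
\Gamma(k)=\int\bar g(|k|,|k'|)\,\mu_\Psi(dk').
\]
Here $\bar g$ is the component along $\varphi_k$ of the sum of the three contractions of the symbol, averaged over the direction of $k'$. It is real, because rotation by $\pi$ and complex conjugation both reverse all wave vectors. The same expansion for $\psi_*$ shows that $\bar g(k_c,k_c)=g$.

The contractions involve the symbol of $L^{-1}$ at $0$ and at $k\pm k'$. If $\vartheta$ is the angle between $k$ and $\mp k'$, then $|k\pm k'|\ge c|\vartheta|$. By Lemma \ref{l:spec}(3), changing the radii by $s$ changes this symbol by at most $C\min(1,s/|\vartheta|)\le C(s/|\vartheta|)^{1/2}$. So $\bar g$ is H\"older continuous with exponent $1/2$.

By \eqref{e:anorm} and \eqref{e:PsiG}, $\mu_\Psi$ has mass $\eps^2q+O(\eps^{5/2})$. By \eqref{e:dens}, $\int r^{1/2}d\mu_\Psi\le C\eps^{5/2}$. Since $m=\alpha\nu-gq$, the first chaos of $PI$ is $e(D)\Psi$ with
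\[
|e(k)|=\big|\eps^2m-\nu\eps^2(K\varphi_k,\varphi_k)_{\sH}+\Gamma(k)\big|\le C\eps^2(r+\eps)^{1/2}.
\]
Finally $\int h|e|^2d\mu_\Psi\le C\eps^7\int_\cA(r+\eps)h^2dk\le C\eps^5$. Thus $I$ is harmless.

\subsection{The flux}
For $d=1$ we take $U=U'$. For $d=2$ let $\zeta$ be a smooth radial cutoff equal to $1$ on the unit ball. With the flux $\bar v_h$ of $U'$, set
\[
U=U'-U^\flat,\qquad U^\flat=\big(\beta\,\zeta(\eps^{-5}D)\bar v_h,0,0\big).
\]
Only $Z^e$ and $\Psi_2$ carry flux. This flux has mean zero by isotropy. It has a bounded spectral density, and so does its drift. Hence $U^\flat$ and its drift are $\cO_1(\eps^5)$, and its martingale part is $\cO_1(\eps^3)$ on $[0,T_\eps]$. So \eqref{e:res} is not affected. The bounds $\cO_1(1)$ persist because the kernel of $\zeta(\eps^{-5}D)$ is bounded in $L^1$. Finally $U-u_A=\cO(\eps^{3/2})$ by \eqref{e:PsiG} and \eqref{e:Psi1}. This proves Theorem \ref{t:res}. \qed

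\section{Approximation}\label{s:app}
Fix $\eta>0$ and put
\[
\kappa=\eta\log(1/\eps),\qquad \Lambda=\eps^{-10},\qquad G=\big((\Delta_x+k_c^2)^2+\kappa\eps^2\big)^{-1/2}.
\]
An event holds \emph{with overwhelming probability} if its complement has probability $O(\eps^l)$ for every $l$.

\subsection{Gaussian operators}
The next proof is the usual integration by parts proof of the noncommutative Khintchine inequality, see \cite{LP,vH}, except that we keep the two variances apart. This gains a logarithm when they are very different. The classical inequality was applied to random potentials in \cite{BDH}.

\begin{lemma}\label{l:op}
Let $X$ be a centred Gaussian Hilbert--Schmidt operator between real Hilbert spaces. Suppose that one of $\|\E X^*X\|$, $\|\E XX^*\|$ is at most $\mathsf a$ and the other is at most $\mathsf b\le\mathsf a$. Then for integers $p\ge1$
\[
\E\|X\|^{2p}\le\E\|X\|_{HS}^2\,\Big(\mathsf a+\frac{2p\,\mathsf a}{\max(1,\log(\mathsf a/\mathsf b))}\Big)^{p-1}.
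\]
\end{lemma}

\begin{proof}
By approximation and symmetry we may take $X=\sum_j\xi_jX_j$ with square matrices $X_j$, independent standard Gaussians $\xi_j$, and $\|\sum X_j^*X_j\|\le\mathsf a$, $\|\sum X_jX_j^*\|\le\mathsf b$. Let $Xe_i=s_if_i$ be the singular value decomposition. Put $x^j_{ii'}=(f_i,X_je_{i'})$ and $w_{ii'}=\sum_j(x^j_{ii'})^2$. Then $\sum_iw_{ii'}\le\mathsf a$ and $\sum_{i'}w_{ii'}\le\mathsf b$.

For $p\ge2$ and $n=2p-2$, Gaussian integration by parts gives
\[
\E\tr(X^*X)^p=\E\sum_{i,i'}\Big[\sum_{0\le l\le n,\ l\text{ even}}w_{ii'}s_i^ls_{i'}^{n-l}+\sum_{0<l<n,\ l\text{ odd}}\ \sum_jx^j_{ii'}x^j_{i'i}s_i^ls_{i'}^{n-l}\Big].
\]
By H\"older's inequality,
\[
\sum_{i,i'}w_{ii'}s_i^ls_{i'}^{n-l}\le\mathsf a^{1-l/n}\mathsf b^{l/n}\sum_is_i^n .
\]
By the Cauchy--Schwarz inequality and this bound for $l$ and $n-l$, each term with odd $l$ is at most $\sqrt{\mathsf{ab}}\sum_is_i^n$. Let $\mathsf m=\int_0^1\mathsf a^{1-s}\mathsf b^sds$. The even terms with $l>0$ have coefficients adding up to at most $(p-1)\mathsf m$, and $\sqrt{\mathsf{ab}}\le\mathsf m$. So
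\[
\E\tr(X^*X)^p\le(\mathsf a+2p\,\mathsf m)\,\E\tr(X^*X)^{p-1}.
\]
Iterate, and use $\mathsf m\le\mathsf a/\max(1,\log(\mathsf a/\mathsf b))$.
\end{proof}

\subsection{Stability on a block}
For $f\in H^2(\R^d;\sV)$ put $\|f\|_\kappa=\|G^{-1}f\|_{L^2(\R^d;\sV)}$. For $V\in H^3(\R^d;\sV)$ let $[V]$ be the best constant in
\begin{equation}\label{e:form}
\big|\big(B(f_1+f_2,V),f_1+f_2\big)\big|\le[V]\Big(\|f_1\|_\kappa^2+\|f_2\|^2_{L^2(\R^d;\sV)}\Big)
\end{equation}
for all odd $f_1$ and all $f_2$, not necessarily divergence free. This is a seminorm, and $[V]\le C\eps^{-2}\sup|V|_1$.

Fix $0\le\chi\le1$ in $C_c^\infty([-1,1]^d)$ with integral one. Put $\chi_y(x)=\chi((x-y)/\Lambda)$ and $\Box=[-\Lambda,\Lambda]^d$.

\begin{lemma}\label{l:block}
For all $\eta,\eta_0>0$ we have $[\chi_0U_t]\le\eta_0$ with overwhelming probability, uniformly in $t\le T_\eps$.
\end{lemma}

\begin{proof}
For a scalar function $\phi$ let $N(\phi)$ be the operator norm of $G\phi G$ on $L^2(\R^d)$. This seminorm is monotone on nonnegative functions, and
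\begin{equation}\label{e:Nsup}
N(\phi)\le\kappa^{-1}\eps^{-2}\sup|\phi| .
\end{equation}

\emph{Step 1: reduction.} Since $\sV\subset L^\infty(0,1)$, the terms of \eqref{e:form} that contain $f_2$ contribute to $[\chi_0V]$ at most
\begin{equation}\label{e:mixed}
C\sup\nolimits_\Box|V|_1+CN(1_\Box|V|_1^2)^{1/2}.
\end{equation}
The term $(B(f_1,\chi_0V),f_1)$ vanishes if $V$ is odd. In general it contributes at most $CN(1_\Box|V|_1)$.

Alternatively, integrate by parts to move $\partial_z$ from $V$ to $f_1$. Then this term contributes at most
\[
C\sum_{V'}\Big(\int_0^1N(\chi_0V'(\cdot,z))^2dz\Big)^{1/2}+C\eps^{-2}\Lambda^{-1}\sup\nolimits_\Box|V|_1,
\]
where $V'$ runs through the components of $V$ and $\nabla_xV$.

By \eqref{e:sup}, a band-limited field $V=\cO_1(\eps^s)$ satisfies $\sup_\Box|V|_1\le\eps^{s-1/4}$ with overwhelming probability. With \eqref{e:Nsup} this disposes of the odd fields $Z^o$ and $Y$, and of $U^\flat$. It also disposes of \eqref{e:mixed} for $Z^e$ and $\Psi_2$, and of $\sup_\Box|\Psi|_1$. It remains to bound
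\[
N_1=\int_0^1N(\chi_0Z'(\cdot,z))^2dz,\qquad N_2=N(1_\Box|\Psi|_1^2),\qquad N_3=N(1_\Box|\Psi_2|_1),
\]
where $Z'$ is a component of $Z^e$ or $\nabla_xZ^e$.

Fix $l\ge1$ and let $p=\lceil l\log(1/\eps)\rceil$. By Markov's inequality, $N_i\le e\|N_i\|_{L^p}$ outside an event of probability $\eps^l$. So it suffices to show that $\|N_i\|_{L^p}\to0$ as $\eps\to0$. Any fixed power of $\eps^{-1/p}$ is bounded. This applies to the factor $\Lambda^{d/p}$ in \eqref{e:sup} and to the Hilbert--Schmidt norms below, which are bounded by powers of $1/\eps$.

\emph{Step 2: the damped modes.} For each $z$ the field $Z'(\cdot,z)$ has density $\rho\le C\eps^3$. We denote the symbol of $G$ by $G(k)$. The self-adjoint Gaussian operator $X=G\chi_0Z'G$ satisfies
\[
\E X^2=G\chi_0\,(\rho*G^2)(D)\,\chi_0G .
\]
Here $G(k)^2\le\kappa^{-1}\eps^{-2}$ and $\int G(k)^2dk\le C\kappa^{-1/2}\eps^{-1}$. Hence $\|\E X^2\|\le C\kappa^{-3/2}$. Lemma \ref{l:op} and Minkowski's inequality in $z$ give $\|N_1\|_{L^p}\le Cp\kappa^{-3/2}\to0$.

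\emph{Step 3: $N_2$ and $N_3$ in the strip.} Lemma \ref{l:GL} and \eqref{e:PsiG} give
\[
\||\Psi|_1\|_{L^{2p}}\le C\eps p^{1/3}+C\eps^{3/2}p^{1/2}.
\]
The kernel of $L^{-1}$ on band-limited even fields is integrable, so $\||\Psi_2|_1\|_{L^p}\le C\||\Psi|_1\|_{L^{2p}}^2$. By \eqref{e:sup} and \eqref{e:Nsup}, $\|N_2\|_{L^p}+\|N_3\|_{L^p}\le Cp^{2/3}/\kappa\to0$.

\emph{Step 4: $N_2$ in the layer.} We need two estimates:
\begin{equation}\label{e:geom}
\int_{|k'-k|\le s}h(k')\,dk'\le\frac{Cs}\eps\quad\text{for all }k,s,\qquad \eps^3(h*h)(k)\le C\eps^{1/10}\quad\text{for }|k|\ge\eps^{1/2}.
\end{equation}
The first holds because each circle meets the disc in an arc of length at most $2\pi s$. For the second let $s=\eps^{9/10}$. Where one of $k'$, $k-k'$ has distance more than $s$ from the critical circle, the contribution is at most $C\eps^2s^{-2}=C\eps^{1/5}$. Otherwise $||k|^2-2k\cdot k'|\le Cs$, which confines the direction of $k'$ to a set of measure $C(s/|k|)^{1/2}$. This region contributes at most $C\eps^{-1}s^{3/2}\eps^{-1/4}=C\eps^{1/10}$.

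Let $\hat\Psi=(\Psi,\nabla_x\Psi)$. This Hilbert space valued Gaussian field has density $\rho\le C\eps^3h$. Let $\Theta_1$ and $\Theta_2$ be the indicators of $\{|k|\le\eps^{1/2}\}$ and of its complement, and put $X_i=1_\Box\Theta_i(D)\hat\Psi G$. Then $N_2\le4\|X_1\|^2+4\|X_2\|^2$. By homogeneity,
\[
\|\E X_i^*X_i\|\le\sup G^2\,(\rho*\Theta_i),\qquad \|\E X_iX_i^*\|\le\sup\Theta_i\,(\rho*G^2).
\]
Since $\int\rho\le C\eps^2$, all four numbers are at most $C/\kappa$. By \eqref{e:geom} and $G^2\le h$, moreover,
\[
\|\E X_1^*X_1\|\le C\eps^{1/2},\qquad \|\E X_2X_2^*\|\le C\eps^{1/10}.
\]
So Lemma \ref{l:op} applies to both operators with $\mathsf a=C/\kappa$ and $\mathsf b=C\eps^{1/10}$. As $\log(\mathsf a/\mathsf b)\ge c\log(1/\eps)$, we obtain
\begin{equation}\label{e:N2}
\|N_2\|_{L^p}\le Cl/\kappa\to0 .
\end{equation}

\emph{Step 5: $N_3$ in the layer.} For a small fixed $s>0$ split $\Psi_2=\zeta(D/s)\Psi_2+\Psi_2'$. By Lemma \ref{l:spec}(3), $\Psi_2'$ is the convolution of $B(\Psi,\Psi)$ with a Schwartz kernel independent of $\eps$. Hence
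\[
|\Psi_2'(x)|_1\le\int\mathsf k_s(y)|\Psi(x-y)|_1^2\,dy,\qquad \mathsf k_s\in L^1 .
\]
By homogeneity \eqref{e:N2} holds for each translate of $\Psi$. So $\Psi_2'$ contributes at most $C_sl/\kappa$ to $\|N_3\|_{L^p}$.

The mean of $\zeta(D/s)\Psi_2$ is $O(\eps^2)$. By \eqref{e:geom} its second chaos has variance at most $C\eps^6\int_{|k|\le Cs}h*h\le C\eps^4s$. Hypercontractivity, \eqref{e:sup} and \eqref{e:Nsup} bound its contribution by $C(1+p\sqrt s)/\kappa$. Thus $\limsup_{\eps\to0}\|N_3\|_{L^p}\le Cl\sqrt s/\eta$, and $s$ is arbitrary.
\end{proof}

\subsection{Stopping the approximation}
The flux of $U$ has no spectrum in $\{|k|<\eps^5\}$. It therefore has a homogeneous band-limited stream function $s$, obtained from it by a convolution kernel of $L^1$-norm $O(\eps^{-5})$. So $\mathsf C_{\chi_y}U$ is defined by \eqref{e:cut}, and $\Lambda^{-d}\int\mathsf C_{\chi_y}U\,dy=U$. For $\eta_0>0$, to be fixed below, define
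\begin{gather*}
\tau_y=\inf\big\{t\ge0:\ [\mathsf C_{\chi_y}U_t]\ge2\eta_0\ \text{ or }\ \|\mathsf C_{\chi_y}U_t\|_{H^3(\R^d;\sV)}\ge\Lambda^2\big\},\\
U^y_t=1_{\{\tau_y>0\}}\,\mathsf C_{\chi_y}U_{t\wedge\tau_y},\qquad \tilde U=\Lambda^{-d}\int_{\R^d}U^y\,dy .
\end{gather*}
Then $\tilde U$ is a homogeneous adapted process in $\cV$. Let $\tilde M$ be its martingale part. Surely $[U^y_t]\le2\eta_0$ and $|\tilde U|_1\le C\Lambda^2$.

\begin{lemma}\label{l:stop}
We have $\tilde U-U=\cO_1(\eps^l)$ for every $l$, and \eqref{e:res} holds for $\tilde U$ and $\tilde M$.
\end{lemma}

\begin{proof}
We first show that $\tau_0>T_\eps$ with overwhelming probability. Apply Lemma \ref{l:block} at the points of a time grid of mesh $\eps^{10}$. There are polynomially many of them. By Theorem \ref{t:res} and \eqref{e:sup},
\[
\big\|\sup\nolimits_\Box|U_t-U_{t'}|_1\big\|_{L^p}\le C_p\Lambda^{d/p}|t-t'|^{1/2}\qquad\text{for }|t-t'|\le1,
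\]
and the same holds for $\eps^5s$. By Kolmogorov's criterion the following hold with overwhelming probability on $\Box\times[0,T_\eps]$. The oscillation of $U$ on each grid interval is at most $\eps^4$. The fields $U$, $\eps^5s$ and their first three $x$-derivatives are at most $\eps^{-1/4}$ in $\sV$. Since $\nabla\chi_0=O(\eps^{10})$, also $|\mathsf C_{\chi_0}U-\chi_0U|_1\le\eps^4$. As $[V]\le C\eps^{-2}\sup|V|_1$, neither stopping condition occurs.

Now $\tilde U-U=\Lambda^{-d}\int(U^y-\mathsf C_{\chi_y}U)\,dy$. The integrand, its drift and its martingale part vanish on $\{\tau_y>T_\eps\}$, and their $L^p$-norms are bounded by fixed powers of $1/\eps$. By the inequalities of H\"older and Minkowski, $\tilde U-U$, its drift and its martingale part are $\cO_1(\eps^l)$ for every $l$. The claim on the residual follows from \eqref{e:star}.
\end{proof}

\subsection{The error estimate}
\begin{theorem}\label{t:main}
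Let $d\in\{1,2\}$, $\mathrm{Pr}>0$, $\nu\in\R$ and $T_0,C_0,\delta>0$, and let $W$ satisfy Assumption \ref{a:noise}. There are $C,\eps_0>0$ with the following property. Let $\eps<\eps_0$, and let $u_A$ be as in Section \ref{s:GL} for $d=1$, or as in Section \ref{s:H} for $d=2$. Then every homogeneous Leray solution of \eqref{e:RB} satisfies \eqref{e:main}.
\end{theorem}

\begin{proof}
We use the relative energy, as in proofs of weak-strong uniqueness. Let $R=u-\tilde U$. The process $V=U^0$ is bounded and continuous in $\mathcal X$. For almost all $t$ we claim that
\begin{align*}
\E(u_t,V_t)={}&\E(u_0,V_0)+\eps^{3/2}\E(W_t,M^V_t)\\
&+\int_0^t\E\big[(L_bu,V)+(B(u,V),u)+(u,\dot V)\big]ds,
\end{align*}
where $M^V$ is the martingale part of $V$. To see this, write the increment over a step $[s,s']$ of a partition as $(u_{s'}-u_s,V_{s'})+(u_s,V_{s'}-V_s)$. Use \eqref{e:weak} in the first term and the martingale property in the second. Choose partitions along which the step approximations of $u$ converge in $L^2$. The sums converge by dominated convergence, since $|(B(u,V),u)|\le C_\eps\int_\Box|u|_{\sV}^2dx$.

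By homogeneity, $\Lambda^{-d}\E(f,U^0)=\langle f,\tilde U\rangle$ for homogeneous $f$, and similarly for the other terms. We thus obtain a formula for $\langle u_t,\tilde U_t\rangle$. Combine it with \eqref{e:energy} and with It\^o's formula for $\|\tilde U_t\|^2$. Since $\langle B(u,\tilde U),\tilde U\rangle=0$, the nonlinear terms add up to
\[
-\langle B(u,\tilde U),u\rangle+\langle B(\tilde U,\tilde U),R\rangle=-\langle B(R,\tilde U),R\rangle .
\]
All terms are integrable because $|\tilde U|_1$ is bounded. We arrive at
\begin{equation}\label{e:rel}
\begin{aligned}
\|R_t\|^2\le{}&\|R_0\|^2+\|\tilde M_t-\eps^{3/2}W_t\|^2\\
&+2\int_0^t\Big[-\mathcal D(R)+\nu\eps^2\langle KR,R\rangle-\langle B(R,\tilde U),R\rangle-\langle\Res(\tilde U),R\rangle\Big]ds .
\end{aligned}
\end{equation}

Let $\chi'$ be a smooth cutoff at scale $\Lambda$ that equals $1$ on $\Box$. Apply \eqref{e:form} with $f_1=\chi'PR$, which is odd, and $f_2=\chi'(1-P)R$. Derivatives of $\chi'$ are $O(\Lambda^{-1})$, and on the range of $P$ the norms of $\sH$ and $\sV$ are equivalent. So \eqref{e:gap} gives
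\[
|\langle B(R,\tilde U),R\rangle|=\Lambda^{-d}\big|\E(B(R,U^0),R)\big|\le C_1\eta_0\big(\mathcal D(R)+\kappa\eps^2\|R\|^2\big),
\]
where $C_1$ does not depend on $\eta$ or $\eta_0$. Fix $\eta_0=1/(2C_1)$. Furthermore
\[
|\langle\Res(\tilde U),R\rangle|\le\tfrac12\big(\mathcal D(R)+\eps^2\|R\|^2\big)+\tfrac12\|\Res(\tilde U)\|_*^2 .
\]
For small $\eps$, \eqref{e:rel} and Lemma \ref{l:stop} now yield
\[
\|R_t\|^2\le\|R_0\|^2+C\eps^{3-\delta}+2\kappa\eps^2\int_0^t\|R_s\|^2ds .
\]
The Gronwall factor is $e^{2\kappa T_0}=\eps^{-2\eta T_0}$. Choose $\eta=\delta/(2T_0)$. Since $\tilde U-u_A=\cO(\eps^{3/2})$, this proves \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Nu}]
We have $\mathrm{Nu}-1=\langle Ku,u\rangle/(2b)$. By \eqref{e:main} we may replace $u$ by $u_A$ at the cost $O(\eps^{5/2-\delta})$. By \eqref{e:anorm} and the bound on $n$,
\[
\langle Ku_A,u_A\rangle=\int(K\varphi_k,\varphi_k)_{\sH}\,d\mu_a=\alpha\eps^2q+O(\eps^3\log(1/\eps)).
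\]
The limit of $q$ is given by Lemma \ref{l:H}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ba} A. Basson, Spatially homogeneous solutions of 3D stochastic Navier--Stokes equations and local energy inequality, Stochastic Process. Appl. 118 (2008).
\bibitem{BB16} L. A. Bianchi, D. Bl\"omker, Modulation equation for SPDEs in unbounded domains with space-time white noise -- linear theory, Stochastic Process. Appl. 126 (2016).
\bibitem{BB20} L. A. Bianchi, D. Bl\"omker, The impact of white noise on a supercritical bifurcation in the Swift--Hohenberg equation, arXiv:2005.09676.
\bibitem{BBS} L. A. Bianchi, D. Bl\"omker, G. Schneider, Modulation equation and SPDEs on unbounded domains, Comm. Math. Phys. 371 (2019); arXiv:1706.02558.
\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez, Tail bounds for the Dyson series of random Schr\"odinger equations, arXiv:2502.02566.
\bibitem{Bl} D. Bl\"omker, Approximation of the stochastic Rayleigh--B\'enard problem near the onset of convection and related problems, Stoch. Dyn. 5 (2005).
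\bibitem{BHP05} D. Bl\"omker, M. Hairer, G. A. Pavliotis, Modulation equations: stochastic bifurcation in large domains, Comm. Math. Phys. 258 (2005).
\bibitem{BHP07} D. Bl\"omker, M. Hairer, G. A. Pavliotis, Multiscale analysis for stochastic partial differential equations with quadratic nonlinearities, Nonlinearity 20 (2007).
\bibitem{Br} S. A. Brazovskii, Phase transition of an isotropic system to a nonuniform state, Sov. Phys. JETP 41 (1975).
\bibitem{Ch} S. Chandrasekhar, Hydrodynamic and Hydromagnetic Stability, Oxford, 1961.
\bibitem{CE} P. Collet, J.-P. Eckmann, The time dependent amplitude equation for the Swift--Hohenberg problem, Comm. Math. Phys. 132 (1990).
\bibitem{Fe} W. Feller, An Introduction to Probability Theory and Its Applications II, 2nd ed., Wiley, 1971.
\bibitem{FGST} R. Fukuizumi, Y. Gao, G. Schneider, M. Takahashi, Pattern formation in 2d stochastic anisotropic Swift--Hohenberg equation, arXiv:2212.00976.
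\bibitem{Gr} R. Graham, Hydrodynamic fluctuations near the convection instability, Phys. Rev. A 10 (1974).
\bibitem{vH} R. van Handel, Structured random matrices, arXiv:1610.05200.
\bibitem{Ja} S. Janson, Gaussian Hilbert Spaces, Cambridge, 1997.
\bibitem{Jo} D. D. Joseph, On the stability of the Boussinesq equations, Arch. Rational Mech. Anal. 20 (1965).
\bibitem{KSM} P. Kirrmann, G. Schneider, A. Mielke, The validity of modulation equations for extended systems with cubic nonlinearities, Proc. Roy. Soc. Edinburgh A 122 (1992).
\bibitem{LS} A. Logioti, G. Schneider, Validity of the stochastic Ginzburg--Landau approximation in higher space dimensions -- a Wiener algebra approach, arXiv:2601.18406.
\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, C. R. Acad. Sci. Paris 303 (1986).
\bibitem{MW} A. Moinat, H. Weber, Local bounds for stochastic reaction diffusion equations, Electron. J. Probab. 25 (2020).
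\bibitem{MS} R. Mulet, D. A. Stariolo, Langevin dynamics of fluctuation induced first order phase transitions: self consistent Hartree approximation, arXiv:cond-mat/0607185.
\bibitem{NW} A. C. Newell, J. A. Whitehead, Finite bandwidth, finite amplitude convection, J. Fluid Mech. 38 (1969).
\bibitem{OA} J. Oh, G. Ahlers, Thermal-noise effect on the transition to Rayleigh--B\'enard convection, Phys. Rev. Lett. 91 (2003).
\bibitem{S94} G. Schneider, Error estimates for the Ginzburg--Landau approximation, Z. Angew. Math. Phys. 45 (1994).
\bibitem{S99} G. Schneider, Global existence results for pattern forming processes in infinite cylindrical domains -- applications to 3D Navier--Stokes problems, J. Math. Pures Appl. 78 (1999).
\bibitem{SH} J. Swift, P. C. Hohenberg, Hydrodynamic fluctuations at the convective instability, Phys. Rev. A 15 (1977).
\bibitem{VF} M. I. Vishik, A. V. Fursikov, Mathematical Problems of Statistical Hydromechanics, Kluwer, 1988.
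\end{thebibliography}

\end{document}
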